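\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\loc}{{\rm loc}}

\title{Low Mach number limit under large temperature variations:\\
Planar weak solutions with ill prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

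\begin{document}
\maketitle

\begin{abstract}
We justify the low Mach number limit for weak solutions of the
Navier--Stokes--Fourier system for a monatomic gas in $\R^2$, with
temperature variations of arbitrary size. The initial velocity and the
scaled pressure fluctuation are only required to have bounded energy.
The solutions obey uniform bounds and converge, along a subsequence, to a
solution of the zero Mach number system with heat conduction on its whole
life span. Under a condition on the range of the initial temperature alone,
the convergence is global in time.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with slow flows of a gas in which the temperature
differences do not vanish with the Mach number, as in combustion and in
strongly heated convection. Heat conduction then makes the gas expand and
contract at leading order, and the limit velocity is not solenoidal.
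Our aim is to perform this limit for \emph{weak solutions} with
\emph{ill prepared data of finite energy}.

The density $\vr$, the temperature $\vt$ and the velocity $\vu$ satisfy the
scaled \emph{Navier--Stokes--Fourier system} in $(0,\infty)\times\R^2$:
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\frac1{\ep^2}\nabla p(\vr,\vt)
 =\Div\bS(\vt,\nabla\vu),\label{i2}\\
\partial_t(\vr s)+\Div(\vr s\vu)-\Div\big(\kappa(\vt)\nabla\log\vt\big)
 =\sigma.\label{i3}
\end{gather}
Here $p$ is the pressure and $s$ the specific entropy. The viscous stress and
the entropy production rate obey
\begin{gather}
\bS(\vt,\nabla\vu)=\mu(\vt)\big(\nabla\vu+\nabla^t\vu-\Div\vu\,\mathbb I\big)
 +\eta(\vt)\Div\vu\,\mathbb I,\notag\\
\sigma\ge\frac{\ep^2}{\vt}\,\bS:\nabla\vu+\kappa(\vt)|\nabla\log\vt|^2,\label{i4}
\end{gather}
with equality in \eqref{i4} for smooth solutions. As $|x|\to\infty$, the state
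$(\vr,\vt,\vu)$ tends to $(\bar\vr,\bar\theta,0)$, where
$\bar\vr,\bar\theta>0$. The Mach number is $\ep$, while the Reynolds and
P\'eclet numbers are of order one.

Initially, the pressure differs from a constant $\bar p$ by $O(\ep)$, and the
temperature is close to a \emph{non-constant} profile $\theta_0$.
The formal limit is the \emph{zero Mach number system}
(see Majda and Sethian \cite{MaSe}, Lions \cite{Li}):
\begin{gather}
\partial_t r+\Div(r\vv)=0,\qquad
\tfrac52\bar p\,\Div\vv=\Div\big(\kappa(\theta)\nabla\theta\big),\label{l1}\\
\partial_t(r\vv)+\Div(r\vv\otimes\vv)+\nabla\Pi=\Div\bS(\theta,\nabla\vv),\label{l2}
\end{gather}
where $r=r(\theta)$ is the density of the gas at the pressure $\bar p$ and
the temperature $\theta$.

For strong solutions, this limit was justified by Alazard \cite{Al},
building on the work of M\'etivier and Schochet \cite{MeSc} on the Euler
system. Domains with boundary were treated by Ju and Ou \cite{JuOu},
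Sun \cite{Su}, and recently by Gu, Jiang, Ju and Ou \cite{GJJO}. Flows near a
diffusion wave were studied by Ju, Li and Meng \cite{JLM}. These results need
data bounded in Sobolev spaces of higher order, and they are either local in
time or perturbative. The limit for weak solutions goes back to Lions and
Masmoudi \cite{LiMa} and Desjardins and Grenier \cite{DeGr} for barotropic
fluids, and to Feireisl and Novotn\'y \cite{FN07,FN09} for heat conducting
fluids. In the latter theory the initial temperature is $\bar\theta+O(\ep)$.
If $\theta_0$ is not constant, the dissipation balance on which that theory
rests gives only $\int\vr|\vu|^2\le c\ep^{-2}$, because it does not prevent
heat from being converted into motion. We know of no published uniform bound
on the kinetic energy of weak solutions in this regime.

We prove such a bound in two space dimensions and identify the limit.
The profile $\theta_0$ may be large and has only one derivative in $L^2$.
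The initial momenta need only converge weakly. No solution of
\eqref{l1}, \eqref{l2} is assumed to exist. It is produced by the limit
process, and the convergence lasts until its $L^4$ norm blows up.
Blow up is excluded for small temperature oscillation and arbitrary velocity,
the setting in which Lions \cite[Section 8.8]{Li} solved the target system
globally. It is also excluded for arbitrary data if $\mu$ and $\kappa$ are
related as in Bresch, Essoufi and Sy \cite{BES} and Liao \cite{Liao};
see also \cite{BGZ}. The proof uses the scale invariance of the energy in the
plane, and we make no claim about three dimensional flows.

The basic tool is the relative energy built on the ballistic free energy,
introduced in \cite{FN12}. It was applied to singular limits with ill prepared
data in \cite{FN13,FN14}, where the comparison state is obtained from auxiliary
acoustic and transport equations. Three further ingredients are needed here.
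\begin{itemize}
\item The relative energy sees temperature errors of size $\ep$, and the limit
temperature need not be that accurate. Our comparison temperature solves a
linear parabolic equation \emph{driven by the weak solution itself}.
\item The resulting errors are cubic and critical. They are controlled by a
space-time $L^4$ bound on the density fluctuation, which we prove for weak
solutions that may contain vacuum and concentrations.
\item The constants in that bound depend on the energy we wish to estimate.
We show that they multiply only terms which vanish as $\ep\to0$, by local
decay of sound in the rough limit medium. This closes the estimate without
any smallness.
\end{itemize}

Section \ref{s2} fixes the hypotheses and the notions of solution, and
Section \ref{s3} states the results. The relative energy inequality is derived
in Section \ref{s4} and turned into uniform bounds in Section \ref{s5}.
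Acoustic waves are treated in Section \ref{s6}, and the convergence proof is
finished in Section \ref{s7}. Section \ref{s8} concerns the life span of the
limit.

\section{Preliminaries, weak solutions}\label{s2}

We write $Q_T=(0,T)\times\R^2$, $\|\cdot\|_m$ for the norm of $L^m(\R^2)$, and
$\int$ for the integral over $\R^2$. The relation $f\approx g$ means
$c^{-1}g\le f\le cg$. For $f\in W^{1,2}(\R^2)$ and $2\le m<\infty$, we often use
\begin{equation}\label{GN}
\|f\|_m\le c_m\|f\|_2^{2/m}\|\nabla f\|_2^{1-2/m},\qquad
\|f\|_m\le c_m|\{f\ne0\}|^{1/m}\|\nabla f\|_2 .
\end{equation}

\subsection{Constitutive relations}

We adopt the monatomic gas of the existence theory in \cite[Chapter 3]{FN09}.
The pressure, the internal energy and the entropy are
\begin{gather*}
p=p_M+\tfrac a3\vt^4,\qquad \vr e=\tfrac32p_M+a\vt^4,\qquad
\vr s=\vr s_M+\tfrac{4a}3\vt^3,\\
p_M=\vt^{5/2}P(\vr\vt^{-3/2}),\qquad s_M=S(\vr\vt^{-3/2}).
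\end{gather*}
Here $P\in C^1[0,\infty)\cap C^3(0,\infty)$, $P(0)=0$, $P'>0$ on $[0,\infty)$,
and, for $y>0$,
\begin{equation}\label{c1}
\begin{gathered}
0<\tfrac53P(y)-yP'(y)\le cy,\qquad \lim_{y\to\infty}y^{-5/3}P(y)>0,\\
S'(y)=-\frac32\,\frac{\frac53P(y)-yP'(y)}{y^2},\qquad \lim_{y\to\infty}S(y)=0 .
\end{gathered}
\end{equation}
This allows $p_M=\vr\vt$ on any prescribed compact set of states.
The coefficients $\mu,\eta,\kappa\in C^1[0,\infty)$ satisfy
\begin{equation}\label{c2}
\mu(\vt)\approx1+\vt,\qquad 0\le\eta(\vt)\le c(1+\vt),\qquad
\kappa(\vt)\approx1+\vt^3 .
\end{equation}
The existence theory needs radiation, whereas \eqref{l1}, \eqref{l2} contain
none. Accordingly, we assume
\begin{equation}\label{c3}
a=a_\ep\in[0,1],\qquad a_\ep/\ep^2\to0\quad\text{as }\ep\to0 .
\end{equation}

\subsection{Isobaric states and relative energy}

We choose the unit of mass so that $\bar p=p_M(\bar\vr,\bar\theta)=2/5$.
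The isobaric density $r(\theta)$ is defined by $p_M(r(\theta),\theta)=\bar p$.
By \eqref{c1}, $r'<0$. We set
\begin{gather*}
s_*(\theta)=s_M(r(\theta),\theta),\qquad c_p=(1/r)'>0,\qquad g=1/r-\theta s_*,\\
\nu=\frac{\kappa}{rc_p},\qquad K(\theta)=\int_{\bar\theta}^\theta\kappa(y)\,dy,\qquad
R(\theta)=\int_{\bar\theta}^\theta r(y)\kappa(y)\,dy .
\end{gather*}
The specific enthalpy of the molecular part is $\frac52p_M/\vr$, which equals
$1/r$ on isobaric states. The relations of Gibbs and Maxwell therefore give
\begin{equation}\label{Max}
g'=-s_*,\qquad ds_M=c_p(\theta)\,(d\log\vt-dp_M)\quad\text{at }(r(\theta),\theta).
\end{equation}

Fix a compact interval $I\subset(0,\infty)$ containing $\bar\theta$.
For $\Theta\in I$, the ballistic free energy relative to the state
$(r(\Theta),\Theta)$ is
\begin{equation}\label{H}
H_\Theta(\vr,\vt)=\vr e-\Theta\vr s-g(\Theta)\vr+\bar p+\tfrac a3\Theta^4 .
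\end{equation}
Fix also a smooth function $B$ with $0\le B'\le1$, $B(y)=y-1$ on $[0,3/2]$, and
$B=3/4$ on $[2,\infty)$. We measure the distance from $(r(\Theta),\Theta)$ by
\begin{equation}\label{var}
b=B\Big(\frac\vr{r(\Theta)}\Big),\quad z=\log\frac\vt\Theta,\quad
Z=\frac25\big(z+e^{3z/2}-1\big),\quad \xi=\vr\big(s_M-s_*(\Theta)\big).
\end{equation}
Thus $Z=z+O(z^2)$ near zero. By \eqref{c2},
\begin{equation}\label{Z}
\begin{gathered}
|z|+|\vt-\Theta|\le c|Z|,\qquad (dZ/dz)^2\approx\kappa(\vt)\le c(1+Z^2),\\
|\kappa(\vt)-\kappa(\Theta)|\le c|Z|\sqrt{\kappa(\vt)} .
\end{gathered}
\end{equation}

\begin{Lemma}\label{LH}
Let $H=H_\Theta(\vr,\vt)$. Let $\alpha(\Theta)>0$ and $\beta(\Theta)$ be the values
of $\vr\partial_\vr p_M$ and $\vt\partial_\vt p_M$ at $(r(\Theta),\Theta)$.
Uniformly in $\Theta,\Theta'\in I$ and $a\in[0,1]$,
\begin{gather}
H\approx b^2+Z^2\ \text{ if } |b|\le\tfrac12,\ |Z|\le1,\qquad
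H\approx1+p_M+a\vt^4\ \text{ otherwise},\label{H1}\\
(\vr+|\xi|+a\vt^3)^{4/3}\le c(1+H),\qquad
H_\Theta\le c\big(H_{\Theta'}+|\Theta-\Theta'|^2\big),\label{H2}\\
\Big|\frac\xi{(rc_p)(\Theta)}-z+p_M-\bar p\Big|\le c(H+Z^2),\label{H3}\\
\Big|p_M-\bar p-\alpha b-\beta\frac{Z}{\max\{1,|Z|\}}\Big|\le cH.\label{H4}
\end{gather}
\end{Lemma}

\begin{proof}
Hypothesis \eqref{c1} gives $0\le S(y)\le c(1+y^{-2/5})$ and
\begin{equation}\label{pM}
p_M\approx\vr\vt+\vr^{5/3},\qquad \partial_\vr p_M\ge c^{-1}(\vt+\vr^{2/3}),\qquad
\vr+|\xi|\le c\,p_M^{3/5}.
\end{equation}
We have $H=H_M+\frac a3(\vt-\Theta)^2(3\vt^2+2\vt\Theta+\Theta^2)$, where
$H_M=\frac32p_M-\Theta\xi-\vr/r+\bar p$. The function $H_M$ and its gradient
vanish at $(r,\Theta)$. Moreover,
\[
\partial_\vt H_M=\tfrac32(1-\Theta/\vt)\,\partial_\vt p_M,\qquad
\partial^2_\vr H_M(\vr,\Theta)=\vr^{-1}\partial_\vr p_M(\vr,\Theta),
\]
and both derivatives of $p_M$ are positive for $\vr>0$. This proves the first
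part of \eqref{H1}, and shows that $H_M$ is bounded away from zero in the
complementary region. Since $p_M-c\le H_M\le c(1+p_M)$ by \eqref{pM}, the second
part follows, and so does the first bound in \eqref{H2}. The second bound in
\eqref{H2} holds because \eqref{H1} can be written as
\[
H\approx\min\{1,|\vr-r(\Theta)|^2+|\vt-\Theta|^2\}\,(1+p_M+a\vt^4).
\]
Finally, \eqref{H3} and \eqref{H4} follow from Taylor's formula and \eqref{Max}
if $|b|\le\frac12$ and $|Z|\le1$, and from \eqref{Z}, \eqref{H1}, \eqref{pM} otherwise.
\end{proof}

\subsection{Weak solutions}

A triple $(\vr,\vt,\vu)$, with $\vr\ge0$ and $\vt>0$ a.e., is a
\emph{weak solution} with the data $(\vr_0,\vt_0,\vu_0)$ if:
\begin{itemize}
\item for each $T>0$, the function $\vr|\vu|^2+H_{\bar\theta}(\vr,\vt)$ belongs to
$L^\infty(0,T;L^1)$, and $\vu$, $\log(\vt/\bar\theta)$, $\vt^{3/2}-\bar\theta^{3/2}$
belong to $L^2(0,T;W^{1,2})$;
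\item equations \eqref{i1}--\eqref{i3}, including the initial values of $\vr$,
$\vr\vu$, $\vr s$, hold for test functions in $C_c^\infty([0,\infty)\times\R^2)$,
where $\sigma$ is a Radon measure on $[0,\infty)\times\R^2$ satisfying \eqref{i4};
\item for each $h\in C^1[0,\infty)$ with $h'$ of compact support,
\begin{equation}\label{ren}
\partial_th(\vr)+\Div(h(\vr)\vu)+(\vr h'(\vr)-h(\vr))\Div\vu=0
\end{equation}
in the sense of distributions;
\item for a.a. $\tau>0$, the total dissipation inequality holds:
\begin{equation}\label{td}
\int\Big(\frac{\ep^2}2\vr|\vu|^2+H_{\bar\theta}(\vr,\vt)\Big)(\tau)
+\bar\theta\,\sigma([0,\tau]\times\R^2)
\le\int\Big(\frac{\ep^2}2\vr_0|\vu_0|^2+H_{\bar\theta}(\vr_0,\vt_0)\Big).
\end{equation}
\end{itemize}

\begin{Remark}
This is the solution concept of \cite{FN09}, with the total energy balance
replaced by \eqref{td}, as is usual on unbounded domains. For $a>0$, global weak
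solutions with large data are constructed on bounded domains in \cite{FN09}
(see \cite{ChFe} for a treatment that includes dimension two). The passage to
unbounded domains by exhaustion is carried out, in dimension three, in
\cite{JJN}. We do not repeat these constructions. Our results apply to every
family of solutions with the properties listed above.
\end{Remark}

\subsection{Target system}

Let $X_T$ be the Banach space of all $k\in C([0,T];W^{1,2})$ with
$\partial_tk,\nabla^2k\in L^2(Q_T)$. By \eqref{GN}, $\nabla k\in L^4(Q_T)$ for
$k\in X_T$. We call $(\theta,\vv)$ a \emph{finite energy solution} of the target
system on $[0,T]$, with the data $(\theta_0,\mathbf m_0)$, if $\theta$ takes
values in $I$,
\begin{gather}
k=K(\theta)\in X_T,\qquad \vv\in L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2}),\notag\\
\partial_tk+\vv\cdot\nabla k=\nu(\theta)\Delta k,\qquad k(0)=K(\theta_0),\qquad
\Div\vv=\Delta k,\label{t1}
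\end{gather}
and \eqref{l2} holds, with $(r\vv)(0)=\mathbf m_0$, for solenoidal test functions
in $C_c^\infty([0,T)\times\R^2)$. The differential equations in \eqref{t1} are
equivalent to \eqref{l1}.

\subsection{A linear parabolic equation}

\begin{Lemma}\label{LP}
Let $\tilde\nu:Q_T\to\nu(I)$ be measurable, $\vw\in L^4(Q_T)$, $f\in L^2(Q_T)$ and
$k_0\in W^{1,2}$. The problem
\[
\partial_tk+\vw\cdot\nabla k=\tilde\nu\Delta k+f,\qquad k(0)=k_0,
\]
has a unique solution in $X_T$. It has the following properties.

{\rm(i)} With a non-decreasing function $c(\cdot)$ independent of $T$,
\[
\sup_{[0,T]}\|\nabla k\|_2+\|\partial_tk\|_{L^2(Q_T)}+\|\nabla^2k\|_{L^2(Q_T)}
\le c(\|\vw\|_{L^4(Q_T)})\big(\|\nabla k_0\|_2+\|f\|_{L^2(Q_T)}\big).
\]

{\rm(ii)} Let $\tilde\nu_n:Q_T\to\nu(I)$ and $\vw_n$ converge to $\tilde\nu$ and $\vw$
locally in measure, with $\vw_n$ bounded in $L^4(Q_T)$, and let $k_{0,n}\to k_0$
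in $W^{1,2}$. Then the corresponding solutions converge to $k$ in $X_T$.

{\rm(iii)} If $f=0$, then
$\operatorname{ess\,inf}k_0\le k\le\operatorname{ess\,sup}k_0$.
\end{Lemma}

\begin{proof}
Multiply the equation by $-\Delta k$ and use
\[
\|\vw\cdot\nabla k\|_2\|\Delta k\|_2\le c\|\vw\|_4\|\nabla k\|_2^{1/2}\|\Delta k\|_2^{3/2}.
\]
The inequalities of Young and Gronwall bound $\nabla k$ and $\nabla^2k$, and the
equation then bounds $\partial_tk$. This proves (i) and uniqueness. Existence
follows by the method of continuity, starting from the heat equation.

In (ii), $k_n-k$ solves the $n$-th equation with the source
$(\tilde\nu_n-\tilde\nu)\Delta k-(\vw_n-\vw)\cdot\nabla k$. This tends to zero in
$L^2(Q_T)$, by dominated convergence and because $|\vw_n-\vw|^2\to0$ weakly in
$L^2(Q_T)$. So (i) applies. Statement (iii) follows from (ii) and the classical
maximum principle, after mollifying the coefficients and $k_0$.
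\end{proof}

\section{Main results}\label{s3}

We assume that there are functions $\theta_{0,\ep}:\R^2\to I$ such that
\begin{gather}
\theta_{0,\ep}-\bar\theta\to\theta_0-\bar\theta\ \text{ in }W^{1,2}(\R^2),\qquad
\theta_0-\bar\theta\in L^{3/2}(\R^2),\label{d1}\\
\int\Big(\frac12\vr_{0,\ep}|\vu_{0,\ep}|^2
+\frac1{\ep^2}H_{\theta_{0,\ep}}(\vr_{0,\ep},\vt_{0,\ep})\Big)\le E_0,\qquad
\vr_{0,\ep}\vu_{0,\ep}\to\mathbf m_0\ \text{ in }\mathcal D'(\R^2).\label{d2}
\end{gather}
The constant $E_0$ and the interval $I$ are arbitrary. For instance, the bound
in \eqref{d2} holds if $\vt_{0,\ep}=\theta_{0,\ep}=\theta_0$ and
$\vr_{0,\ep}=r(\theta_0)+\ep\vr^{(1)}_\ep\ge0$, with $\vr^{(1)}_\ep$ and
$\sqrt{\vr_{0,\ep}}\,\vu_{0,\ep}$ bounded in $L^2$.

\begin{Theorem}\label{T1}
Assume \eqref{c1}--\eqref{c3}. Let $(\vr_\ep,\vt_\ep,\vu_\ep)$ be weak solutions of
\eqref{i1}--\eqref{i4} whose data satisfy \eqref{d1}, \eqref{d2}.
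For every sequence $\ep\to0$ there are a subsequence, a time
$T_{\max}\in(0,\infty]$ and a pair $(\theta,\vv)$ with the following properties.

For each $T<T_{\max}$, the pair $(\theta,\vv)$ is a finite energy solution of
\eqref{l1}, \eqref{l2} on $[0,T]$ with the data $(\theta_0,\mathbf m_0)$, and
\begin{equation}\label{m1}
\limsup_{\ep\to0}\Big[\operatorname*{ess\,sup}_{(0,T)}
\Big(\|\sqrt{\vr_\ep}\vu_\ep\|_2
+\Big\|\frac{p_M(\vr_\ep,\vt_\ep)-\bar p}{\ep}\Big\|_{L^1+L^2}\Big)
+\|\nabla\vu_\ep\|_{L^2(Q_T)}\Big]<\infty .
\end{equation}
Furthermore,
\begin{equation}\label{m2}
\begin{aligned}
\vu_\ep&\to\vv&&\text{in }L^2(0,T;L^2_\loc)\text{ and weakly in }L^2(0,T;W^{1,2}),\\
\vt_\ep-\theta&\to0&&\text{in }L^2(0,T;W^{1,2}),\\
\vr_\ep-r(\theta)&\to0&&\text{in }L^\infty(0,T;L^2+L^{5/3}),\\
\ep^{-1}\big(p_M(\vr_\ep,\vt_\ep)-\bar p\big)&\to0&&\text{in }L^2(0,T;L^1_\loc).
\end{aligned}
\end{equation}
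Finally, the solution is maximal:
\begin{equation}\label{m3}
T_{\max}<\infty\quad\text{implies}\quad\int_0^{T_{\max}}\|\vv\|_4^4\,dt=\infty .
\end{equation}
\end{Theorem}

\begin{Theorem}\label{T2}
In the situation of Theorem \ref{T1}, the following holds.

{\rm(i)} Let $I_0=[\operatorname{ess\,inf}\theta_0,\operatorname{ess\,sup}\theta_0]$.
There is $\delta_0>0$, depending only on $P$, $\kappa$ and $I$, such that
$T_{\max}=\infty$ whenever
\begin{equation}\label{osc}
\operatorname*{osc}_{I_0}\,(R+2\mu)\le\delta_0\min_{I_0}\mu .
\end{equation}

{\rm(ii)} Suppose that the target system has a finite energy solution
$(\tilde\theta,\tilde\vv)$ on $[0,T]$, with the data $(\theta_0,\mathbf m_0)$, such that
\[
K(\tilde\theta),\ \tilde\vv\in C([0,T];W^{3,2}),\qquad
\partial_t\tilde\vv\in C([0,T];W^{1,2}).
\]
Then $T_{\max}>T$, and \eqref{m1}, \eqref{m2} hold on $(0,T)$ for the whole family,
with the limit $(\tilde\theta,\tilde\vv)$.
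\end{Theorem}

\begin{Remark}
Condition \eqref{osc} restricts neither the velocity, nor the acoustic energy,
nor $\nabla\theta_0$. It holds if the oscillation of $\theta_0$ is below a
threshold independent of $\ep$. It holds for an arbitrary oscillation if
$2\mu'=-r\kappa$ on $I_0$, or if $\mu$ is a sufficiently large constant on $I_0$.
\end{Remark}

Sections \ref{s4}--\ref{s7} contain the proof of Theorem \ref{T1}. We take
$\ep\le1$ and usually drop the index $\ep$.

\section{Relative energy inequality}\label{s4}

\subsection{The comparison temperature}

For a scalar or vector function $f$, put
\[
f^\flat=\frac f{\max\{1,\ep|f|\}},\qquad f^\sharp=f-f^\flat .
\]
Both are $1$-Lipschitz functions of $f$. Let $\omega_\ep=\ep^{-2}\omega(\cdot/\ep)$,
where $\omega\ge0$ is a mollifier supported in the unit disc. Let $\hat\vt$ be the
point of $I$ nearest to $\vt$. We define $k=k_\ep$ by
\begin{equation}\label{k}
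\partial_tk+\vu^\flat\cdot\nabla k=\nu_\ep\Delta k,\qquad
\nu_\ep=\omega_\ep*\nu(\hat\vt),\qquad k(0)=K(\theta_{0,\ep}).
\end{equation}
Lemma \ref{LP} applies on every $[0,T]$, since $\vu^\flat\in L^2\cap L^\infty(Q_T)$.
It shows that $k$ takes values in $K(I)$. The comparison temperature is
\[
\Theta=K^{-1}(\ell),\qquad \ell=\omega_\ep*k .
\]
From now on $r$, $H$ and the variables \eqref{var} refer to this $\Theta$.
We write $\zeta=Z/\ep$ and $D_t=\partial_t+\vu\cdot\nabla$.

Let $\delta(t)=\sup_x\|\nabla k(t)\|_{L^2(\{|y-x|<\ep\})}$. Then
\begin{equation}\label{sup}
\ep|\nabla\ell|+\ep^2\big(|\nabla^2\ell|+|\partial_t\ell|\big)
+\ep^3|\nabla\partial_t\ell|\le c\,\delta(t).
\end{equation}
For the space derivatives this is the Cauchy--Schwarz inequality. For the time
derivatives we convolve \eqref{k} with $\omega_\ep$, integrate by parts once in
the diffusion term, and use $|\vu^\flat|+|\nabla\nu_\ep|\le c/\ep$.
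In particular, $\Theta$ is Lipschitz on $Q_T$, and $Z\in L^2(0,T;W^{1,2})$.

\subsection{The inequality}

We multiply \eqref{i3} by $\Theta$ and \eqref{i1} by $g(\Theta)$, and add.
Using $g'=-s_*$, we obtain
\begin{equation}\label{Psi}
\partial_t\Psi+\Div\mathbf F=\Sigma+\mathcal R,
\end{equation}
where
\begin{align*}
\Psi&=\Theta\vr s+g(\Theta)\vr-1-\tfrac a3\Theta^4=\vr e-\tfrac32\bar p-H,\\
\mathbf F&=\big(\Theta\xi+\vr/r+\tfrac{4a}3\Theta\vt^3\big)\vu
 -\Theta\kappa(\vt)\nabla\log\vt,\\
\Sigma&=\Theta\big(\sigma-\kappa(\vt)|\nabla\log\vt|^2\big)+\Theta\kappa(\vt)|\nabla z|^2\ge0,\\
\mathcal R&=\xi D_t\Theta+\kappa(\vt)\nabla\Theta\cdot\nabla z+\mathcal A,\qquad
\mathcal A=\tfrac{4a}3\big(\vt^3D_t\Theta-\Theta^3\partial_t\Theta\big).
\end{align*}
For fixed $\ep$, the functions $\vr-r$, $\xi$ and $a(\vt^3-\Theta^3)$ belong to
$L^\infty(0,T;L^2+L^{4/3})$ by Lemma \ref{LH}. Also
$\kappa(\vt)|\nabla z|\le c(1+|Z|)|\nabla Z|$. Hence $\mathcal R\in L^1(Q_T)$ and
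$\mathbf F\in L^1(0,T;L^1+L^2)$.

The same identity holds with $\bar\theta$ in place of $\Theta$, and its right-hand
side is then $\bar\theta\sigma$. We subtract the two identities and test with
$\chi(x/L)$, where $\chi\in C_c^\infty$ equals $1$ near the origin. The flux terms
vanish as $L\to\infty$, because the gradients of these cut-offs are bounded in
$L^2\cap L^\infty$ and their supports leave every compact set.
Adding \eqref{td}, we find, for a.a. $\tau>0$,
\begin{equation}\label{REI}
\cE(\tau)+\frac1{\ep^2}\Sigma([0,\tau]\times\R^2)\le
\Phi_\ep(\tau):=\cE_0-\frac1{\ep^2}\int_0^\tau\!\!\int\mathcal R,\qquad
\cE=\int\Big(\frac12\vr|\vu|^2+\frac H{\ep^2}\Big).
\end{equation}
Here $\cE_0$ is $\cE$ evaluated at the data and $\Theta(0)$. It is bounded uniformly
in $\ep$, by \eqref{H2}, \eqref{d2} and $\|\Theta(0)-\theta_{0,\ep}\|_2\le c\ep$.
The function $\Phi_\ep$ is continuous.

In the plane, $\|\nabla\vu+\nabla^t\vu-\Div\vu\,\mathbb I\|_2^2=2\|\nabla\vu\|_2^2$.
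Thus \eqref{i4}, \eqref{c2}, \eqref{Z} and \eqref{REI} give
\begin{equation}\label{D}
\int_0^\tau\cD\,dt\le c\,\Phi_\ep(\tau),\qquad
\cD=\|\nabla\vu\|_2^2+\|\nabla\zeta\|_2^2 .
\end{equation}

\subsection{Continuation argument}

The next statement says that any uniform bound on $\Phi_\ep$ improves to one that
depends only on the limit flow.

\begin{Proposition}\label{P}
There is a non-decreasing function $\Gamma:[0,\infty)\to[0,\infty)$, determined by
the data and the constitutive relations, with the following property.
Suppose that, along a sequence $\ep\to0$ and for some constant $M$,
\begin{equation}\label{boot}
\Phi_\ep\le M\ \text{ on }[0,T_\ep],\qquad T_\ep\to T\in[0,\infty).
\end{equation}
Then, along a subsequence, \eqref{m2} holds on $(0,T')$ for all $T'<T$, where
$(\theta,\vv)$ is a finite energy solution on $[0,T]$ with the data
$(\theta_0,\mathbf m_0)$. Moreover,
\begin{equation}\label{impr}
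\limsup_{\ep\to0}\ \max_{[0,T_\ep]}\Phi_\ep\le\Gamma\big(\|\vv\|_{L^4(Q_T)}\big).
\end{equation}
For $T=0$ the assertion is only \eqref{impr}, with the bound $\Gamma(0)$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{T1}, given Proposition \ref{P}]
For an integer $M>\sup_\ep\cE_0$, let $T_\ep(M)$ be the first time at which
$\Phi_\ep=M$, or $\infty$ if there is none. Along a diagonal subsequence,
$T_\ep(M)\to T(M)\in[0,\infty]$ for every $M$. Put $T_{\max}=\sup_MT(M)$.
If $T(M)=0$, then \eqref{impr} gives $M\le\Gamma(0)$. Hence $T_{\max}>0$.

For $T<T_{\max}$, condition \eqref{boot} holds with $T_\ep=T$, some $M$, and all
small $\ep$. This gives \eqref{m1}, by \eqref{REI}, \eqref{D} and Lemma \ref{LH}.
Proposition \ref{P} and a second diagonal extraction give $(\theta,\vv)$ on
$[0,T_{\max})$ together with \eqref{m2}.

Suppose that $T_{\max}$ and $\|\vv\|_{L^4(Q_{T_{\max}})}$ are both finite.
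Applying \eqref{impr} with $T_\ep=T_\ep(M)$, we get
$M\le\Gamma(\|\vv\|_{L^4(Q_{T_{\max}})})$ for every $M$, which is absurd.
This proves \eqref{m3}.
\end{proof}

\section{Uniform bounds}\label{s5}

In Sections \ref{s5}--\ref{s7} we assume \eqref{boot} and work in $Q=Q_{T_\ep}$.
We distinguish two kinds of constants, both independent of $\ep$:
\emph{$C$ may depend on $M$ and $\sup T_\ep$, whereas $c$ may not.}

\subsection{Energy bounds}

Following \cite{FN09}, we split $Q$ into the \emph{residual set}
\[
\cO=\{|b|>1/2\}\cup\{|Z|>1\}\cup\{\ep|\vu|>1\},
\]
with time sections $\cO(t)$, and its complement, the \emph{essential set}.
The functions $\vu^\sharp$ and $\zeta^\sharp$ vanish outside $\cO$.
Let $Y=|\vu^\flat|+|\zeta^\flat|$. By \eqref{H1} and \eqref{GN}, for a.a. $t<T_\ep$,
\begin{gather}
\ep^{-2}|\cO(t)|+\|Y\|_2^2+\|b/\ep\|_2^2\le c\,\cE\le cM,\qquad
\|Y\|_4^4\le c\,\cE\cD,\label{b1}\\
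\|\vu^\sharp\|_m+\|\zeta^\sharp\|_m\le C\ep^{2/m}\cD^{1/2},\qquad2\le m<\infty.\label{b2}
\end{gather}
On the essential set $|\vr-r|\le c|b|$, while $\int_{\cO(t)}\vr\le C\ep^2$.
The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{b3}
\|\vr\vu-r\vu^\flat\|_1\le C\ep .
\end{equation}
By \eqref{D} and \eqref{b1}, $\vu^\flat$ is bounded in $L^4(Q)$. Set
\[
G=|\partial_tk|+|\nabla^2k|+|\nabla k|^2,\qquad\gamma(t)=\|G(t)\|_2^2 .
\]
Lemma \ref{LP} gives
\begin{equation}\label{b4}
\sup_{[0,T_\ep]}\big(\|k\|_{W^{1,2}}+\delta\big)+\int_0^{T_\ep}\gamma\,dt\le C .
\end{equation}

\subsection{Pressure estimates}

The dissipation $\cD$ contains no derivative of the density. The following
estimate is a substitute. It also improves the bound on the residual set by the
factor $\ep^2$, after integration in time.

\begin{Proposition}\label{PP}
Let $J=(1-\ep^2\Delta)^{-1}$ and $\cN=1+H+Z^2+(1+H)^{3/4}\ep^2|\vu|^2$. Then
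\begin{equation}\label{pe}
\iint_Q\big(b^4+|b-Jb|^2+\ep^2|\nabla Jb|^2\big)+\iint_\cO\cN\le C\ep^4 .
\end{equation}
\end{Proposition}

\begin{proof}
We test the momentum equation with a potential of the truncated density, as in
the pressure estimates of \cite{Li}. Here the potential is screened at the
length $\ep$.

\emph{Step 1: Scaling.}
In the variables $t/\ep^2$, $x/\ep$, with the velocity $\ep\vu$, all equations and
definitions take their form for $\ep=1$. The quantities $\cE$, $\|\nabla k\|_2$,
$\int\cD\,dt$ and $\int\gamma\,dt$ are unchanged. We use these variables
throughout the proof and show \eqref{pe} with $\ep=1$. The time interval now has
length $T_\ep/\ep^2$. By \eqref{c3}, the integral over it of
\[
\Lambda=\cD+\gamma+a^2
\]
is at most $C$. From \eqref{sup} and \eqref{b1}--\eqref{b4} we have, for fixed
$4\le m<\infty$ and $2\le m'<\infty$,
\begin{equation}\label{p1}
\begin{gathered}
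\|Y\|_m+\|\nabla\Theta\|_4\le C\Lambda^{1/4},\qquad
\|\nabla\Theta\|_2+\|\nabla\Theta\|_\infty\le C,\\
\|\vu^\sharp\|_{m'}+\|Z^\sharp\|_{m'}+\|\partial_t\Theta\|_2
+\|\vu\cdot\nabla\Theta\|_2\le C\Lambda^{1/2}.
\end{gathered}
\end{equation}
For $Y$ we use \eqref{GN} if $\Lambda\le1$, and its bound in $L^2\cap L^\infty$ if
$\Lambda>1$. Since $\vt^4\le c|Z|^{8/3}$ for $Z>1$, we also have
\begin{equation}\label{p2}
\int_{\{Z>1\}}a\vt^4\le C\min\{1,\Lambda+\Lambda^{4/3}\}\le C\Lambda .
\end{equation}

Let $A=1-J=-\Delta J$, $\tilde\vr=\min\{\vr,2r\}$ and $n=\vr-\tilde\vr$.
With $p_\infty=p(\bar\vr,\bar\theta)$, write
\begin{gather*}
p-p_\infty=p_1+p_2+p_3+\tfrac a3(\Theta^4-\bar\theta^4),\\
p_1=p_M(\tilde\vr,\Theta)-\bar p,\qquad
p_2=p_M(\vr,\vt)-p_M(\tilde\vr,\vt),\qquad
p_3=p(\tilde\vr,\vt)-p(\tilde\vr,\Theta).
\end{gather*}
By \eqref{pM} and \eqref{H1}, $c^{-1}n^{5/3}\le p_2\le cH$. We shall bound the time
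integral of
\[
\cP=\int bAb+\int p_2=\|Ab\|_2^2+\|\nabla Jb\|_2^2+\int p_2 .
\]
Using $|Ab|\le2$, $b=Jb+Ab$ and \eqref{GN}, we get
\begin{equation}\label{p3}
\cP\le C,\qquad\|b\|_4^4\le C\cP,\qquad\|n\|_{5/3}\le C\cP^{1/2}.
\end{equation}
Put $\Xi=(\cP\Lambda)^{1/4}+\Lambda^{1/2}$. Then \eqref{p1} and \eqref{p3} imply
\begin{equation}\label{p4}
\|b\vu\|_2\le C\Xi,\qquad\cP^{1/2}\|\vu\|_m^2\le C\Xi^2\quad(4\le m<\infty).
\end{equation}

\emph{Step 2: Coercivity.}
We claim that
\begin{equation}\label{p5}
\int(p-p_\infty)Ab\ge C^{-1}\cP-C\big(\cP^{1/2}\Xi+\Lambda\big).
\end{equation}
The operator $J$ is the convolution with a positive, radially decreasing kernel
$j$ of mass one and finite second moment. Hence
\[
\int p_1Ab=\frac12\iint j(x-y)\big(p_1(x)-p_1(y)\big)\big(b(x)-b(y)\big)\,dx\,dy .
\]
Regard $p_1$ as a function of $(\lambda,\Theta)\in[0,2]\times I$, where
$\lambda=\tilde\vr/r$, and note that $b=B(\lambda)$. The derivative
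$\partial_\lambda p_1$ is bounded away from zero. The derivative $\partial_\Theta p_1$
is bounded, is of class $C^1$ near $\lambda=1$, and vanishes there. So
$|\partial_\Theta p_1|\le c|b|$. Since $0\le B'\le1$,
\[
\big(p_1(x)-p_1(y)\big)\big(b(x)-b(y)\big)
\ge c^{-1}|b(x)-b(y)|^2-c\,b(y)^2|\Theta(x)-\Theta(y)|^2 .
\]
Consequently,
\[
\int p_1Ab\ge c^{-1}\int bAb-c\|b\|_4^2\|\nabla\Theta\|_4^2
\ge c^{-1}\int bAb-C(\cP\Lambda)^{1/2}.
\]

Where $p_2>0$, the function $b$ takes its maximal value $3/4$. Outside $\cO(t)$ we
have $b\le1/2$, and $|\cO(t)|\le C$. At such points, therefore,
\[
Ab(x)\ge\frac14\int_{\R^2\setminus\cO(t)}j(x-y)\,dy\ge C^{-1}.
\]
This gives $\int p_2Ab\ge C^{-1}\int p_2$.

Next, let $\beta_a=\beta(\Theta)+\frac{4a}3\Theta^4$. Taylor's formula, \eqref{Z} and
\eqref{pM} yield
\[
|p_3-\beta_aZ^\flat|\le c\big(|b||Z^\flat|+|Z^\flat|^2+|Z^\sharp|+a\vt^41_{\{Z>1\}}\big).
\]
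By \eqref{p1}--\eqref{p3}, the integral of this error against $|Ab|$ is at most
$C(\cP^{1/2}\Xi+\Lambda)$. It remains to consider
$h=\beta_aZ^\flat+\frac a3(\Theta^4-\bar\theta^4)$, for which
\[
\Big|\int hAb\Big|=\Big|\int\nabla h\cdot\nabla Jb\Big|\le C(\Lambda\cP)^{1/2}.
\]
This proves \eqref{p5}.

\emph{Step 3: The momentum equation.}
Take a non-decreasing $h$ in \eqref{ren} that is the identity on $[0,3\max_Ir]$.
Then $h(\vr)/r$ is a bounded solution of a transport equation with the velocity
$\vu\in L^2(W^{1,2})$ and a locally integrable source. It may be renormalized by
$B$, see \cite{DiLi}. As $B(h(\vr)/r)=b$, we obtain
\[
\partial_tb+\Div(b\vu)=f,\qquad
f=b\Div\vu-\frac\vr rB'\Big(\frac\vr r\Big)\big(\Div\vu+D_t\log r\big),
\]
and $\|f\|_2\le C\Lambda^{1/2}$ by \eqref{p1}. Let $\varphi=-\nabla Jb$, so that
\[
\Div\varphi=Ab,\qquad\partial_t\varphi=\nabla J\big(\Div(b\vu)-f\big).
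\]
The operator $\nabla^2J$ is bounded on $L^m$ for $1<m<\infty$. The operator
$\nabla J$ is bounded on $L^\infty$ and maps $L^2$ to $W^{1,2}$. Thus
\[
\|\varphi\|_2+\|\varphi\|_\infty+\|\nabla\varphi\|_m\le C\quad(2\le m<\infty),\qquad
\|\nabla\varphi\|_2\le\cP^{1/2}.
\]
For a.a. $\tau_1<\tau_2$, equation \eqref{i2} gives
\begin{equation}\label{p6}
\begin{split}
\int_{\tau_1}^{\tau_2}\!\!\int(p-p_\infty)Ab
={}&\Big[\int\vr\vu\cdot\varphi\Big]_{\tau_1}^{\tau_2}\\
&-\int_{\tau_1}^{\tau_2}\!\!\int\big(\vr\vu\cdot\partial_t\varphi
+\vr\vu\otimes\vu:\nabla\varphi-\bS:\nabla\varphi\big).
\end{split}
\end{equation}
To justify this, mollify $b$ in $x$ first. The left-hand side passes to the limit
because $p-p_\infty\in L^\infty(L^1+L^2)$ and the mollifications of $Ab$ converge
boundedly a.e. and in $L^2$. The other terms converge in the norms used below.

The bracket is bounded by $C$, by \eqref{b3}. In the next term we split
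$\vr=r+(\tilde\vr-r)+n$, where $|\tilde\vr-r|\le c|b|$. By \eqref{p1}--\eqref{p4},
\begin{align*}
\Big|\int r\vu\cdot\partial_t\varphi\Big|
&\le c\|\Div(r\vu)\|_2\big(\|b\vu\|_2+\|f\|_2\big)\le C\Xi^2,\\
\Big|\int(\tilde\vr-r)\vu\cdot\partial_t\varphi\Big|
&\le c\|b\vu\|_2\big(\|b\vu\|_2+\|f\|_2\big)\le C\Xi^2,\\
\Big|\int n\vu\cdot\partial_t\varphi\Big|
&\le c\|n\|_{5/3}\|\vu\|_5\big(\|\vu\|_5+\|f\|_2\big)\le C\Xi^2 .
\end{align*}
Similarly, since $|\bS|\le c(1+|Z^\sharp|)|\nabla\vu|$,
\begin{align*}
\int\vr|\vu|^2|\nabla\varphi|
&\le c\|\vu\|_4^2\|\nabla\varphi\|_2+\|n\|_{5/3}\|\vu\|_{10}^2\|\nabla\varphi\|_5\le C\Xi^2,\\
\int|\bS||\nabla\varphi|
&\le c\|\nabla\vu\|_2\big(\|\nabla\varphi\|_2+\|Z^\sharp\|_4\|\nabla\varphi\|_4\big)\le C\Xi^2 .
\end{align*}
Combining these bounds with \eqref{p5} and \eqref{p6}, we find
\[
\int\cP\,dt\le C+C\int\big(\cP^{3/4}\Lambda^{1/4}+\cP^{1/2}\Lambda^{1/2}+\Lambda\big)\,dt .
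\]
The left-hand side is finite by \eqref{p3}. Young's inequality gives
$\int\cP\,dt\le C$, which bounds the first integral in \eqref{pe}.

\emph{Step 4: The residual set.}
We have $|\cO(t)|\le c(\|b\|_4^4+\|Y\|_4^4)\le C(\cP+\Lambda)$, and
\[
\cN\le c\big(1+p_2+|Z^\sharp|^2+a\vt^41_{\{Z>1\}}+(1+H)^{3/4}|\vu^\sharp|^2\big).
\]
The integral of the last term over $\cO(t)$ is at most $C\|\vu^\sharp\|_8^2$.
Hence $\int_{\cO(t)}\cN\le C(\cP+\Lambda)$, and the proof is complete.
\end{proof}

\subsection{The pressure fluctuation}

We return to the original variables and set
\[
q=\alpha(\Theta)\frac b\ep+\beta(\Theta)\zeta^\flat,\qquad V=Y+|q| .
\]
By \eqref{b1} and \eqref{pe}, $V$ is bounded in $L^\infty(0,T_\ep;L^2)\cap L^4(Q)$.
Splitting $b=Jb+(b-Jb)$ and using the bound on $\nabla\Theta$ in $L^4(Q)$, we get
\begin{equation}\label{q1}
q=q'+q'',\qquad\|q'\|_{L^2(0,T_\ep;W^{1,2})}\le C,\qquad\|q''\|_{L^2(Q)}\le C\ep .
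\end{equation}
Since $|b|\le c\ep V$, Lemma \ref{LH} gives the pointwise bounds
\begin{align}
|p-\bar p-\ep q|+|\Psi-\tfrac32\ep q|&\le c(H+a)&&\text{in }Q,\label{q2}\\
H+Z^2+|\vr-r|^2+\xi^2+\ep^2(1+\vr)|\vu|^2&\le c\,\ep^2V^2&&\text{in }Q\setminus\cO,\label{ess}\\
(1+\vr+|\xi|+a\vt^3)(1+\ep^2|\vu|^2)+a\vt^4&\le c\,\cN&&\text{in }\cO.\label{res}
\end{align}

\section{Acoustic waves}\label{s6}

\subsection{Weak limits}

Fix $\hat T>\sup T_\ep$. For $T_\ep<t<\hat T$ we redefine $\vu^\flat=0$, $q=0$,
$\nu_\ep=\nu(\bar\theta)$, and continue $k_\ep$ by solving \eqref{k} with these
coefficients. Nothing changes in $Q$, and $k_\ep$ is bounded in $X_{\hat T}$.
By the Aubin--Lions lemma, along a subsequence,
\begin{gather*}
k_\ep\to k_*\quad\text{in }C([0,\hat T];L^2_\loc)\cap L^2(0,\hat T;W^{1,2}_\loc),
\qquad k_*\in X_{\hat T},\\
\vu^\flat\to\vv\quad\text{weakly-(*) in }L^\infty(0,\hat T;L^2)\cap L^2(0,\hat T;W^{1,2}).
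\end{gather*}
Let $\theta=K^{-1}(k_*)$. Then $\Theta\to\theta$ in $C([0,\hat T];L^2_\loc)$.
By \eqref{Z}, \eqref{b1} and \eqref{b2},
\begin{equation}\label{w1}
\|\vt-\Theta\|_{L^2(Q)}+\|Z\|_{L^2(Q)}+\|\nabla Z\|_{L^2(Q)}\le C\ep .
\end{equation}
Hence $\nu_\ep\to\nu(\theta)$ locally in measure in $Q_T$, and \eqref{k} gives
\begin{equation}\label{w2}
\partial_tk_*+\vv\cdot\nabla k_*=\nu(\theta)\Delta k_*\ \text{ in }Q_T,\qquad
k_*(0)=K(\theta_0).
\end{equation}
The goal of this section is to prove, along a further subsequence, that
\begin{equation}\label{goal}
q\to0,\quad\vu^\flat\to\vv\quad\text{in }L^2(0,\hat T;L^2_\loc),\qquad
\Div\vv=\Delta k_*\ \text{ in }Q_T .
\end{equation}
By the bounds in $L^\infty(L^2)$, it is enough to work on $(0,T')$ with $T'<T$.
In particular, there is nothing to prove if $T=0$.

\subsection{Acoustic equation}

We write \eqref{Psi} and \eqref{i2} as
\begin{equation}\label{ac}
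\partial_t\Psi+\Div(\vu^\flat-\nabla\ell)=\Div\mathbf E_1+E_2,\qquad
\ep\partial_t(\vr\vu)+\nabla q=\Div\mathbb E_3,
\end{equation}
where
\begin{gather*}
\mathbf E_1=\vu^\flat-\nabla\ell-\mathbf F,\qquad E_2=\Sigma+\mathcal R,\\
\mathbb E_3=\ep(\bS-\vr\vu\otimes\vu)-\ep^{-1}(p-\bar p-\ep q)\mathbb I .
\end{gather*}
Note that
$\Theta\kappa(\vt)\nabla\log\vt-\nabla\ell
=\Theta\kappa(\vt)\nabla z+(\kappa(\vt)-\kappa(\Theta))\nabla\Theta$.
So \eqref{Z}, \eqref{sup}, \eqref{ess} and \eqref{res} give
\begin{align*}
|\mathbf E_1|&\le c\big(\ep V^2+aY+\ep^{-1}\cN1_\cO
 +(1+|Z|)(|\nabla Z|+|Z||\nabla\ell|)\big),\\
|\mathcal R|&\le C\big((\ep V+a)(|\partial_t\ell|+Y|\nabla\ell|)+\ep^{-2}\cN1_\cO
 +(1+|Z|)|\nabla Z||\nabla\ell|\big).
\end{align*}
We use \eqref{REI}, \eqref{pe}, \eqref{q2}, \eqref{w1}, and $|\nabla\ell|\le C/\ep$ in
the terms quadratic in $Z$. It follows that the measure
$\mathfrak m_\ep=|\mathbf E_1|+|E_2|+|\mathbb E_3|$ satisfies
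\begin{equation}\label{err}
\mathfrak m_\ep\big((0,T_\ep)\times\{|x|<L\}\big)\le C(L)\,\ep\qquad\text{for all }L>0.
\end{equation}

\subsection{Absence of trapped modes}

As in \cite{MeSc}, local decay will follow from the absence of eigenvalues of the
wave operator with frozen coefficients. Fix $t_0\in(0,T)$ and put
$r_0=r(\theta(t_0,\cdot))$. Consider
\[
\mathcal L(\pi,\mathbf y)=-\big(\tfrac23\Div\mathbf y,\ r_0^{-1}\nabla\pi\big),\qquad
\pi\in W^{1,2},\quad\mathbf y\in L^2,\quad\Div\mathbf y\in L^2 .
\]
This operator is skew-adjoint in $L^2(\R^2;\R^3)$ with the squared norm
$\int(\frac32\pi^2+r_0|\mathbf y|^2)$. The space $C_c^\infty$ is a core, and
$\ker\mathcal L=\{\pi=0,\ \Div\mathbf y=0\}$.

Our medium has little regularity and no pointwise rate of decay. We therefore use
the theorem of Koch and Tataru \cite{KoTa}: \emph{if $W\in L^{3/2}(\R^2)$, $E>0$,
and $\phi\in W^{1,2}(\R^2)$ solves $-\Delta\phi-W\phi=E\phi$, then $\phi=0$.}

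\begin{Lemma}\label{LE}
For a.a. $t_0\in(0,T)$, the complexification of $\mathcal L$ has no non-zero
eigenvalue.
\end{Lemma}

\begin{proof}
By \eqref{w2},
\[
\partial_tk_*-\nu(\bar\theta)\Delta k_*
=(\nu(\theta)-\nu(\bar\theta))\Delta k_*-\vv\cdot\nabla k_* .
\]
The right-hand side lies in $L^2(0,T;L^{3/2})$, because $k_*\in L^\infty(0,T;L^6)$
and $\nabla k_*\in L^2(0,T;L^6)$. Also $k_*(0)\in L^{3/2}$ by \eqref{d1}. Maximal
$L^{3/2}$ regularity for the heat equation gives
$k_*(t_0)\in W^{2,3/2}\cap W^{2,2}$ for a.a. $t_0$. For such $t_0$, put $h=r_0^{-1/2}$.
Then $r_0-\bar\vr\in L^{3/2}$ and
$|\Delta h|\le c(|\Delta k_*|+|\nabla k_*|^2)\in L^{3/2}$.

Let $\mathcal L(\pi,\mathbf y)=i\lambda(\pi,\mathbf y)$ with real $\lambda\ne0$.
Then $\Div(h^2\nabla\pi)=-\frac32\lambda^2\pi$. Hence $\phi=h\pi\in W^{1,2}$ solves
\[
-\Delta\phi-W\phi=\tfrac32\lambda^2\bar\vr\,\phi,\qquad
W=\tfrac32\lambda^2(r_0-\bar\vr)-\frac{\Delta h}h\in L^{3/2}.
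\]
Thus $\pi=0$, and then $\mathbf y=0$.
\end{proof}

We turn this into decay by a RAGE argument, used for incompressible limits in
\cite{Fe}. Let $\mathbf Y\perp\ker\mathcal L$. By Lemma \ref{LE}, its spectral measure
has no atoms. Hence
\begin{equation}\label{RAGE}
\sup_{\|\mathbf U\|\le1}\frac1N\int_0^N
|\langle e^{\tau\mathcal L}\mathbf U,\mathbf Y\rangle|^2d\tau
\le\Big(\frac1{N^2}\int_0^N\!\!\int_0^N
|\langle e^{(\tau-\tau')\mathcal L}\mathbf Y,\mathbf Y\rangle|^2d\tau\,d\tau'\Big)^{1/2}\to0
\end{equation}
as $N\to\infty$. The inequality bounds an operator norm by the Hilbert--Schmidt
norm, and the limit is Wiener's theorem.

\subsection{Local decay}

Fix $\phi\in C_c^\infty(\R^2)$ and consider the uniformly bounded functions
\[
d_\ep(t)=\Big|\int q\phi\Big|+\Big|\int(\vu^\flat-\nabla\ell)\cdot\nabla\phi\Big| .
\]
We claim that
\begin{equation}\label{dec}
d_\ep\to0\quad\text{in }L^1(0,T').
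\end{equation}

By \eqref{err} and Fubini's theorem, the functions
\[
t_0\mapsto\ep^{-1}\mathfrak m_\ep\big([t_0,t_0+N\ep]\times\{|x|<L\}\big)
\]
tend to zero in $L^1(0,T')$. Along a subsequence they tend to zero for a.a.
$t_0\in(0,T)$ and all integers $N,L$. Fix such a $t_0$ for which Lemma \ref{LE}
also holds, and fix $N$. The functions
\[
\mathbf U_\ep(\tau)=(q,\vu^\flat-\nabla\ell)(t_0+\ep\tau),\qquad0<\tau<N,
\]
are bounded in $L^\infty(0,N;L^2)$ by a constant $C$ independent of $N$.
Take any subsequence along which they converge weakly-(*), say to
$\mathbf U=(\pi,\mathbf y)$.

Uniformly in $\tau$, we have $r(\Theta(t_0+\ep\tau))\to r_0$ in $L^2_\loc$ and
$\nabla\ell(t_0+\ep\tau)\to\nabla k_*(t_0)$ weakly in $L^2$. By the choice of $t_0$,
together with \eqref{b3} and \eqref{q2}, the limit of \eqref{ac} is
\[
\tfrac32\partial_\tau\pi+\Div\mathbf y=0,\qquad\partial_\tau(r_0\mathbf y)+\nabla\pi=0 .
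\]
Since $C_c^\infty$ is a core, $\mathbf U(\tau)=e^{\tau\mathcal L}\mathbf U_0$ with
$\|\mathbf U_0\|\le C$.

By \eqref{ac}, the integrals of $\Psi/\ep$ and $\vr\vu$ against test functions of
$x$ are bounded in $BV(0,N)$. Hence they converge strongly in $L^1(0,N)$.
By \eqref{b3}, \eqref{q2} and density, so does $\langle\mathbf U_\ep,\mathbf Y\rangle$
for every $\mathbf Y\in L^2$. The two linear functionals in $d_\ep$ vanish on
$\ker\mathcal L$. As the subsequence was arbitrary, \eqref{RAGE} shows that
\[
A_N(t_0):=\limsup_{\ep\to0}\frac1N\int_0^Nd_\ep(t_0+\ep\tau)\,d\tau\to0
\qquad\text{as }N\to\infty .
\]
Translation by $\ep\tau$ changes $\int_0^{T'}d_\ep\,dt$ by at most $CN\ep$.
Fatou's lemma therefore gives
$\limsup_\ep\int_0^{T'}d_\ep\,dt\le\int_0^{T'}A_N\,dt_0$ for each $N$.
Now \eqref{dec} follows by dominated convergence. In particular,
$\Div\vv=\Delta k_*$ in $Q_T$.

Next let $\psi\in C_c^\infty(\R^2;\R^2)$ be solenoidal. By \eqref{i2}, the function
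$\int\vr\vu\cdot\psi$ is bounded in $W^{1,1}(0,T')$. With \eqref{b3}, this gives
\begin{equation}\label{sol}
\int r(\theta)(\vu^\flat-\vv)\cdot\psi\to0\quad\text{in }L^1(0,T').
\end{equation}
Along a subsequence, \eqref{dec} and \eqref{sol} hold for a.a. $t$, for countable
dense families of $\phi$ and $\psi$. For such $t$, we have $q(t)\to0$ weakly in $L^2$.
Moreover, any weak limit point $\vw$ of $\vu^\flat(t)-\vv(t)$ in $L^2$ is
solenoidal, and $\int r(\theta(t))\vw\cdot\psi=0$ for all solenoidal $\psi\in L^2$.
Taking $\psi=\vw$ gives $\vw=0$.

Hence $q$ and $\vu^\flat-\vv$ tend to zero in $L^2(0,T';W^{-1,2}_\loc)$.
Interpolation with \eqref{q1} and with the bound on $\nabla\vu^\flat$ in $L^2(Q)$
proves \eqref{goal}.

\section{Convergence}\label{s7}

\subsection{Identification of the limit}

By \eqref{goal}, both coefficients of \eqref{k} converge locally in measure.
Lemma \ref{LP}(ii) now gives \emph{strong} convergence in the full norm:
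\begin{equation}\label{str}
k_\ep\to k_*\quad\text{in }X_{\hat T}.
\end{equation}
In particular, $\Theta-\theta\to0$ in $C([0,\hat T];W^{1,2})$. Also
\[
|\nabla(\vt-\Theta)|\le c\big(|\nabla Z|+|Z||\nabla\Theta|\big),
\]
which is $O(\ep)$ in $L^2(Q)$ by \eqref{sup}, \eqref{b1} and \eqref{b2}.
Together with Lemma \ref{LH}, \eqref{b2} and \eqref{goal}, this proves \eqref{m2}
on $(0,T')$.

By \eqref{ess} and \eqref{res},
\[
|\vr\vu\otimes\vu-r\vu^\flat\otimes\vu^\flat|\le c\big(\ep V^3+\ep^{-2}\cN1_\cO\big),
\]
which tends to zero in $L^1(Q)$. By \eqref{c2}, $\mu(\vt)$ and $\eta(\vt)$ converge in
$L^2(0,T';L^2_\loc)$. So we may pass to the limit in \eqref{i2} with solenoidal test
functions. In view of \eqref{w2} and \eqref{goal}, the pair $(\theta,\vv)$ is a finite
energy solution on $[0,T]$. It remains to prove \eqref{impr}.

\subsection{Decomposition of the remainder}

Let $\bar G(t,x)=\ep^{-2}\int_{|h|<\ep}G(t,x-h)\,dh$. Then
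\begin{equation}\label{Gb}
|\partial_t\ell|+|\nabla^2\ell|+|\nabla\ell|^2+\ep|\nabla\partial_t\ell|\le c\,\bar G,\qquad
\|\bar G\|_2\le c\,\gamma^{1/2}.
\end{equation}
By \eqref{str}, $\bar G$ converges strongly in $L^2(Q_{\hat T})$, and the functions
$|\nabla k_\ep(t)|^2$ are equi-integrable. By \eqref{goal} and the $L^4$ bound,
$q^2\to0$ weakly in $L^2(Q_{\hat T})$. Therefore
\begin{equation}\label{small}
\iint_Qq^2\bar G\to0,\qquad\delta_\ep:=\sup_{[0,T_\ep]}\delta\to0 .
\end{equation}
These two limits will remove every constant that depends on $M$.

We call a function of $\tau\in[0,T_\ep]$ \emph{controlled} if, for every $\lambda>0$,
its absolute value is at most
\[
\lambda\int_0^\tau\cD\,dt+c(\lambda)\int_0^\tau\gamma\,(1+\cE)\,dt+o(1).
\]
Here $c(\lambda)$ is independent of $M$, and $o(1)\to0$ as $\ep\to0$, uniformly in
$\tau$. Below, $\iint$ is the integral over $Q_\tau$. By \eqref{b1} and Young's
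inequality, the time integrals of
\begin{equation}\label{ctr1}
\gamma,\qquad\cD^{1/2}\gamma^{1/2},\qquad\|Y\|_4^2\gamma^{1/2},\qquad
\|Y\|_4\gamma^{1/4}\big(\cD^{1/2}+\gamma^{1/2}\big)
\end{equation}
are controlled. By \eqref{small} and \eqref{pe}, so are
\begin{equation}\label{ctr2}
\iint V^2\bar G\qquad\text{and}\qquad\delta_\ep\ep^{-4}\iint\cN1_\cO .
\end{equation}

Put $\mathcal C=D_t\ell-\nu(\Theta)\Delta\ell$, so that
$D_t\Theta=\Delta\ell/(rc_p)+\mathcal C/\kappa(\Theta)$. We insert this in
\eqref{REI} and use $-\int z\Delta\ell=\int\kappa(\Theta)\nabla\Theta\cdot\nabla z$.
The result is $\Phi_\ep(\tau)=\cE_0+\sum_{i=1}^5\mathcal I_i$, where
\begin{align*}
\mathcal I_1&=\frac1{\ep^2}\iint\big(\kappa(\Theta)-\kappa(\vt)\big)\nabla\Theta\cdot\nabla z,&
\mathcal I_2&=-\frac1{\ep^2}\iint\Big(\frac\xi{rc_p}-z+p_M-\bar p\Big)\Delta\ell,\\
\mathcal I_3&=-\frac1{\ep^2}\iint\frac{\xi\,\mathcal C}{\kappa(\Theta)},&
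\mathcal I_4&=-\frac1{\ep^2}\iint\Big(\mathcal A+\frac a3(\vt^4-\bar\theta^4)\Delta\ell\Big),\\
\mathcal I_5&=\frac1{\ep^2}\iint(p-p_\infty)\Delta\ell .
\end{align*}

\subsection{Thermal terms}

By \eqref{Z}, $|\mathcal I_1|\le c\iint|\zeta||\nabla\zeta||\nabla\ell|$. The part with
$\zeta^\flat$ is at most $c\int_0^\tau\|Y\|_4\cD^{1/2}\gamma^{1/4}dt$. The part with
$\zeta^\sharp$ is at most $C\delta_\ep$, by \eqref{sup} and \eqref{b2}.
So $\mathcal I_1$ is controlled.

On $\cO$, the integrands of $\mathcal I_2$, $\mathcal I_3$ and $\mathcal I_4$, including the
factor $\ep^{-2}$, are bounded by $c\,\delta_\ep\ep^{-4}\cN$. This follows from
\eqref{H3}, \eqref{sup} and \eqref{res}. It remains to consider the essential set.

There the integrand of $\mathcal I_2$ is at most $cV^2\bar G$. The contribution to
$\mathcal I_4$ is at most
\[
c\,\frac a{\ep^2}\iint\big((|\ell|+Y)\bar G+Y|\nabla\ell|\big)\le C\frac a{\ep^2}=o(1).
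\]
For $\mathcal I_3$, we have $\vu=\vu^\flat$ on the essential set, and \eqref{k} gives
\[
\frac{\mathcal C(x)}\ep=\int\omega_\ep(h)\Big(F_h(x)\Delta k(x-h)
+\mathbf W_h(x)\cdot\nabla k(x-h)\Big)dh,
\]
where
\[
F_h(x)=\frac{\nu_\ep(x-h)-\nu(\Theta(x))}\ep,\qquad
\mathbf W_h(x)=\frac{\vu^\flat(x)-\vu^\flat(x-h)}\ep .
\]
Since $|\hat\vt-\Theta|\le c\ep|\zeta^\flat|$, we have, for $|h|<\ep$,
\[
\|F_h\|_4\le c\big(\|\zeta^\flat\|_4+\|\nabla\Theta\|_4\big)\le c\big(\|Y\|_4+\gamma^{1/4}\big),
\qquad\|\mathbf W_h\|_2^2\le\cD .
\]
As $|\xi|\le c\ep V$, the integrand of $\mathcal I_3$ is at most
\[
c(\lambda)V^2\bar G+\int\omega_\ep(h)\big(F_h^2\,G(\cdot-h)+\lambda|\mathbf W_h|^2\big)\,dh .
\]
By \eqref{ctr1} and \eqref{ctr2}, the terms $\mathcal I_2$, $\mathcal I_3$ and $\mathcal I_4$
are controlled.

\subsection{The pressure term}

The term $\mathcal I_5$ is the work done by thermal expansion. To estimate it we test
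\eqref{i2} with $\nabla\ell$. This is allowed, because $\nabla\ell$ and its first
derivatives belong to $L^2\cap L^\infty(Q)$. For a.a. $\tau$,
\[
\mathcal I_5=\Big[\int\vr\vu\cdot\nabla\ell\Big]_0^\tau
-\iint\vr\vu\cdot\nabla\partial_t\ell-\iint\vr\vu\otimes\vu:\nabla^2\ell+\iint\bS:\nabla^2\ell .
\]
By \eqref{sup}, \eqref{ess}, \eqref{res} and \eqref{Gb},
\[
|\vr\vu-r\vu^\flat||\nabla\partial_t\ell|+\vr|\vu|^2|\nabla^2\ell|
\le c\big(V^2\bar G+\delta_\ep\ep^{-4}\cN1_\cO\big).
\]
Furthermore, using $|\bS|\le c(1+\ep|\zeta^\sharp|)|\nabla\vu|$ and \eqref{b2} in the
second line,
\begin{align*}
\Big|\int r\vu^\flat\cdot\nabla\partial_t\ell\Big|
&=\Big|\int\Div(r\vu^\flat)\,\partial_t\ell\Big|
\le c\big(\cD^{1/2}+\|Y\|_4\gamma^{1/4}\big)\gamma^{1/2},\\
\int|\bS||\nabla^2\ell|&\le c\,\cD^{1/2}\gamma^{1/2}+C\delta_\ep\cD .
\end{align*}
Thus the three space-time integrals in $\mathcal I_5$ are controlled. Finally,
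\eqref{sup}, \eqref{b1} and \eqref{b3} give
\[
\Big|\int\vr\vu\cdot\nabla\ell\Big|\le c\,\cE^{1/2}\|\nabla k\|_2+C\delta_\ep,
\]
and the same holds for the initial data, with $\cE_0$.

\subsection{Closing the estimate}

Let $N_\ep=\sup_{[0,\hat T]}\|\nabla k_\ep\|_2^2+\int_0^{\hat T}\gamma\,dt$.
We have shown that, for a.a. $\tau<T_\ep$,
\[
\Phi_\ep(\tau)\le c(\cE_0+N_\ep)+\frac14\cE(\tau)+\lambda\int_0^\tau\cD\,dt
+c(\lambda)\int_0^\tau\gamma\,(1+\cE)\,dt+o(1).
\]
By \eqref{REI} and \eqref{D}, a small $\lambda$, independent of $M$, lets us absorb the
second and third terms on the right. Gronwall's lemma then gives
\[
\max_{[0,T_\ep]}\Phi_\ep\le c\big(\cE_0+N_\ep+o(1)\big)e^{cN_\ep}.
\]
By \eqref{str}, $N_\ep$ converges to the same expression for $k_*$. The function $k_*$
solves a linear equation with the drift $\vv$, which vanishes for $t>T$.
So Lemma \ref{LP}(i) and \eqref{GN} bound this limit by a non-decreasing function of
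$\|\vv\|_{L^4(Q_T)}$, independent of $M$ and $\hat T$. This proves \eqref{impr}.
The proofs of Proposition \ref{P} and Theorem \ref{T1} are complete.\hfill$\square$

\section{Life span of the limit solution}\label{s8}

We prove Theorem \ref{T2}. In this section $k=K(\theta)$, $r=r(\theta)$,
$R=R(\theta)$ and $\mu=\mu(\theta)$ refer to the limit solution. We sum over repeated
indices and use the convention $\Div(\vw\otimes\vv)_i=\partial_j(w_iv_j)$.

\subsection{Energy identity}

\begin{Lemma}\label{LI}
On a strip $(t_1,t_2)\times\R^2$, let $r\in L^\infty$, $\partial_tr\in L^2$, $\vv\in L^4$
and $\partial_tr+\Div(r\vv)=0$. Let $\vw\in L^\infty(L^2)\cap L^2(W^{1,2})$ be solenoidal,
and suppose that
\[
\partial_t(r\vw)+\Div(r\vw\otimes\vv)=\mathbf f\in L^2(W^{-1,2})+L^{4/3}
\]
holds for solenoidal test functions. Then
$\frac12\frac d{dt}\int r|\vw|^2=\langle\mathbf f,\vw\rangle$ in $\mathcal D'(t_1,t_2)$.
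\end{Lemma}

\begin{proof}
Let a subscript $h$ denote symmetric mollification in time. We test with
$(\chi\vw_h)_h$, where $\chi\in C_c^\infty(t_1,t_2)$. Since $\partial_tr\in L^2$ and
$\vw\in L^4$, Friedrichs' lemma gives $\partial_t((r\vw)_h-r\vw_h)\to0$ in $L^{4/3}$,
locally in time. The time derivative thus contributes
$\frac12\frac d{dt}\int r|\vw|^2+\frac12\int\partial_tr|\vw|^2$ in the limit.
The convective term contributes
$-\frac12\int r\vv\cdot\nabla|\vw|^2=-\frac12\int\partial_tr|\vw|^2$.
\end{proof}

\subsection{Global solutions}

We use the solenoidal velocity $\vw=\vv-\nabla k$, as in \cite{Li,BES,Liao,BGZ}.
Since $r\nabla k=\nabla R$, the field $\partial_t(r\nabla k)$ is a gradient.
So Lemma \ref{LI} applies with $\mathbf f=\Div(\bS-\nabla R\otimes\vv)$. We have
\[
\bS:\nabla\vw=\mu|\operatorname{curl}\vw|^2+2\mu\,\partial_iv_j\partial_jw_i,\qquad
\int\partial_iR\,v_j\partial_jw_i=-\int R\,\partial_iv_j\partial_jw_i,
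\]
and $\int\partial_iv_j\partial_jw_i=0$. Hence, for any constant $c_0$,
\[
\frac12\frac d{dt}\int r|\vw|^2+\int\mu|\operatorname{curl}\vw|^2
=-\int(R+2\mu-c_0)\,\partial_iv_j\partial_jw_i .
\]
By Lemma \ref{LP}(iii), $\theta$ takes values in $I_0$. Let $\mu_0=\min_{I_0}\mu$.
In the rest of this subsection, $c$ depends only on $P$, $\kappa$ and $I$.
The interpolation inequality $\|\nabla R\|_4^2\le c\|R\|_\infty\|\Delta R\|_2$ gives
$\|\nabla^2k\|_2\le c\|\Delta R\|_2$. So \eqref{osc} implies
\begin{equation}\label{g1}
\frac12\frac d{dt}\int r|\vw|^2+\mu_0\|\nabla\vw\|_2^2
\le c\,\delta_0\mu_0\big(\|\nabla\vw\|_2^2+\|\Delta R\|_2^2\big).
\end{equation}
The continuity equation reads $\partial_tr+\vw\cdot\nabla r+\Delta R=0$. Equivalently,
$\partial_tR+\vw\cdot\nabla R=\nu(\theta)\Delta R$. We multiply by $-\Delta R$ and use
$|\int(\vw\cdot\nabla R)\Delta R|\le\|\nabla\vw\|_2\|\nabla R\|_4^2$ to obtain
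\begin{equation}\label{g2}
\frac d{dt}\|\nabla R\|_2^2+c^{-1}\|\Delta R\|_2^2\le c\|\nabla\vw\|_2^2 .
\end{equation}
Add $\mu_0/(2c)$ times \eqref{g2} to \eqref{g1}. If $\delta_0$ is small in terms of $c$,
both right-hand sides are absorbed. Thus $\|\vv\|_2$ is bounded and
$\|\nabla\vv\|_2^2$ is integrable on $(0,T_{\max})$. By \eqref{GN},
$\vv\in L^4(Q_{T_{\max}})$, and \eqref{m3} proves part (i).

\subsection{Regular solutions}

Let $(\tilde\theta,\tilde\vv)$ be as in part (ii), with $\tilde k=K(\tilde\theta)$ and
$\tilde r=r(\tilde\theta)$. Fix $T'<\min\{T,T_{\max}\}$. Constants $C$ may now depend
on the norms of both solutions on $[0,T']$. Put
\[
f=k-\tilde k,\qquad\vw=\vv-\tilde\vv-\nabla f,
\]
so that $\Div\vw=0$ and $f(0)=0$. The function $f$ solves
\[
\partial_tf+\vv\cdot\nabla f-\nu(\theta)\Delta f
=(\nu(\theta)-\nu(\tilde\theta))\Delta\tilde k-(\vw+\nabla f)\cdot\nabla\tilde k .
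\]
Lemma \ref{LP}(i) gives, for $\tau\le T'$,
\begin{equation}\label{u1}
\|f\|_{X_\tau}^2\le C\int_0^\tau\big(\|f\|_{W^{1,2}}^2+\|\vw\|_2^2\big)\,dt .
\end{equation}
We subtract the momentum equations and use
$\partial_t(r\nabla f)=\nabla(r\partial_tf)-\partial_tf\nabla r+\partial_tr\nabla f$.
For solenoidal test functions, and with zero initial value, this gives
\begin{align*}
\partial_t(r\vw)&+\Div(r\vw\otimes\vv)-\Div\bS(\theta,\nabla\vw)+r\vw\cdot\nabla\tilde\vv\\
={}&\Div\big(\bS(\theta,\nabla^2f)+\bS(\theta,\nabla\tilde\vv)
 -\bS(\tilde\theta,\nabla\tilde\vv)-r\nabla f\otimes\vv\big)\\
&-r\nabla f\cdot\nabla\tilde\vv-(r-\tilde r)(\partial_t\tilde\vv+\tilde\vv\cdot\nabla\tilde\vv)
 +\partial_tf\nabla r-\partial_tr\nabla f .
\end{align*}
The norm of the right-hand side in $L^2(0,\tau;W^{-1,2})+L^{4/3}(Q_\tau)$ is at most
$C\|f\|_{X_\tau}$. We extend $r$ to $t<0$ by $r(\theta_0)$, extend $\vv$, $\vw$ and all
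source terms by zero, and apply Lemma \ref{LI}. For
\[
y(\tau)=\operatorname*{ess\,sup}_{(0,\tau)}\|\vw\|_2^2+\int_0^\tau\|\nabla\vw\|_2^2\,dt
\]
we obtain
\[
y(\tau)\le C\int_0^\tau\|\vw\|_2^2\,dt+C\|f\|_{X_\tau}\,y(\tau)^{1/2}.
\]
Together with \eqref{u1} and Gronwall's lemma, this gives $f=0$ and $\vw=0$.

The two solutions therefore agree up to the time $\min\{T,T_{\max}\}$.
Since $\tilde\vv\in L^4(Q_T)$, \eqref{m3} forces $T_{\max}>T$. Thus every sequence
$\ep\to0$ has a subsequence satisfying \eqref{m1} and \eqref{m2} on $(0,T)$ with the
same limit. Hence these hold for the whole family, and Theorem \ref{T2} is
proved.\hfill$\square$

\end{document}
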